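\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Homeo}{\operatorname{Homeo}_+}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\s}{\sigma}
\title{Left-orderable Hyperbolic Groups with Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
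We show that an infinite group with Kazhdan's property (T) can be left-orderable, and so can act faithfully on the line and on the circle. The examples are hyperbolic, and have finite presentations satisfying the small cancellation condition $C(p)$, for any given $p$. We also show that every finitely generated left-orderable group embeds in a left-orderable Kazhdan group, which may be taken to be finitely presented if the original group is. The relators we use contain uniquely positioned subwords, which allocate to each of them its own arcs of the circle. This allows all the relations to be solved in homeomorphisms at once, while leaving enough freedom in the rest of each relator to force property (T).
\end{abstract}

\section{Introduction}\label{sec:intro}

Left-orderable groups arise in algebra, in low-dimensional topology and in dynamics. A group is \emph{left-orderable} if it has a total order invariant under left multiplication. For a countable group this is the same as having a faithful action on the real line by orientation preserving homeomorphisms; see \cite{CR} for an introduction. A countable group has \emph{property (T)}, or is a \emph{Kazhdan group}, if and only if each of its actions by affine isometries on a real Hilbert space has a fixed point \cite[Theorem 2.12.4]{BHV}. It is a long-standing problem whether an infinite Kazhdan group can be left-orderable, or can act faithfully on the circle: see \cite[Chapter 7]{BHV} and \cite{Navas18}.

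Most earlier results point towards a negative answer. By Thurston's stability theorem \cite{Th}, an infinite Kazhdan group has no faithful $C^1$ action on a closed interval. Navas \cite{Navas02} proved that it has no faithful $C^{1+\alpha}$ action on the circle, for $\alpha>1/2$, and this was extended to piecewise smooth actions by Lodha, Matte Bon and Triestino \cite{LMT} and by Cornulier \cite{Co}. Left-orderability also fails for the standard sources of property (T). For lattices in simple Lie groups of higher rank with finite centre this is due to Deroin and Hurtado \cite{DeHu}, following Witte \cite{Wi}, and for random groups at positive density to Orlef \cite{Or}. In the positive direction, there are left-orderable groups $F_2\ltimes\ZZ^2$ with property (T) relative to $\ZZ^2$; there are finitely generated simple left-orderable groups \cite{HL}; and Duchesne \cite{Du} found a Polish group, not locally compact, which has property (T) and acts on the circle. We know of no earlier infinite discrete example.

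Here we answer both questions positively. The condition $C(p)$ is recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
For every integer $p\ge 7$ there is an infinite group $G$ such that
\begin{enumerate}[(a)]
\item $G$ is left-orderable,
\item $G$ has property (T), and
\item $G$ has a finite presentation satisfying $C(p)$, and so is hyperbolic.
\end{enumerate}
Moreover $G$ has an action on the circle with no finite orbit.
\end{theorem}

\begin{theorem}\label{thm:embed}
Let $H$ be a finitely generated left-orderable group. Then $H$ embeds in a left-orderable group $G$ with property (T), obtained from $H$ by adding finitely many generators and relations. In particular, if $H$ is finitely presented then so is $G$.
\end{theorem}

The starting point is an idea used by Duncan and Juh\'asz \cite[Section 3.3]{DJ} to prove a Freiheitssatz for one-relator quotients of partially commutative groups. They single out a generator $t$, treat the syllables between its occurrences as letters, and use a theorem of Duncan and Howie \cite{DH} to locate subwords of the relator which occur in one position only. No piece contains such a subword. A count of these subwords therefore gives a small cancellation condition, however long and repetitive the remainder of the relator may be.

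We put uniquely positioned subwords into our relators by design, and use them to place each relation at its own location on the circle. To be precise we make the following definition.

\begin{defn}\label{def:addressed}
Let $H$ be a group, let $\Omega$ be a finite non-empty set, and let $F$ be the free group on $X=\{a,b\}\cup\{x_\w:\w\in\Omega\}$. A word
\[V=g_0tg_1t\cdots tg_n,\qquad n\ge 0,\]
is \emph{admissible} if each $g_i$ is a word in the alphabet $X\cup H$ (so with no letter from $X^{-1}$) whose first and last letters are $b$. The \emph{addresses} of a pair $r=(\w,\s)\in\Omega^2$ are the words
\[d_{r,1}=ax_\w x_\s a^{-1},\quad d_{r,2}=ax_\w x_\s a,\quad d_{r,3}=ax_\w x_\s b,\quad d_{r,4}=ax_\w x_\s b^{-1},\]
and we set $f_{r,j}=d_{r,j}^{-1}\,t\,d_{r,j}$. Given an admissible word $V_r$ for each $r\in \Omega^2$, the quotient of $H*F*\la t\ra$ by the relations
\begin{equation}\label{eq:rel}
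V_r=f_{r,1}f_{r,2}f_{r,3}f_{r,4},\qquad r\in\Omega^2,
\end{equation}
is called an \emph{addressed group over} $H$.
\end{defn}

\begin{theorem}\label{thm:order}
Let $G$ be an addressed group over a countable left-orderable group $H$. Then $H$ and $F$ embed in $G$, the group $G$ is left-orderable, and $G$ has an action on the circle with no finite orbit.
\end{theorem}

There is no restriction on the lengths of the words $V_r$, or on how they overlap. On the other hand the right hand side of \eqref{eq:rel} always has length $36$. We shall choose the $V_r$ to imitate a long random walk. In the absence of a fixed point such a walk moves a point of Hilbert space further than a word of bounded length can, and this gives property (T).

\begin{example}\label{ex:hyp}
Neither feature of Definition \ref{def:addressed} can be dropped. Let $H=1$, let $|\Omega|=1$ and write $f$ for the right hand side of the single relation \eqref{eq:rel}.
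\begin{enumerate}[1.]
\item The word $V=fa^2$ is not admissible. The relation $V=f$ is equivalent to $a^2=1$, so the resulting group has torsion.
\item The words $b$ and $b^2$ are both admissible. If the same addresses are used for both then $b=f=b^2$, so $F$ does not embed.
\end{enumerate}
\end{example}

\begin{corollary}\label{cor:manifold}
There is an infinite hyperbolic Kazhdan group which acts faithfully by homeomorphisms on every manifold of positive dimension.
\end{corollary}
\begin{proof}
The group of Theorem \ref{thm:main} embeds in $\Homeo(\RR)\cong\Homeo([0,1])$. Let it act on the radial coordinate of an embedded closed ball, and trivially outside the ball.
\end{proof}

\begin{corollary}\label{cor:countable}
A countable group is left-orderable if and only if it embeds in a left-orderable Kazhdan group.
\end{corollary}
\begin{proof}
Every countable left-orderable group embeds in a finitely generated one (see \cite{DS}), to which Theorem \ref{thm:embed} applies. The converse is clear.
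\end{proof}

In several directions Theorem \ref{thm:main} cannot be improved. A non-trivial finitely generated bi-orderable group maps onto $\ZZ$, so is not Kazhdan. A group with a finite $C'(1/6)$ presentation acts properly on a CAT(0) cube complex \cite{Wise}, so is not Kazhdan unless it is finite \cite{NR}; it is therefore essential that pieces are counted rather than measured. The theorems of Thurston and Navas limit the regularity of the actions. We do not decide whether an infinite Kazhdan group can act faithfully on the circle by $C^1$ diffeomorphisms.

Some further ingredients have precedents. Storing many homeomorphisms in one, on disjoint arcs, is familiar from the work of Calegari and Freedman \cite{CF} on distortion; here the stored homeomorphisms involve the one that stores them. Chen and Lodha \cite{CL} solve a single equation in $\Homeo(\RR)$ in their solution of the Wiegold problem. The collapsing argument of Section \ref{sec:redn} is in the spirit of Howie's reducible complexes \cite{Ho}. Obtaining property (T) from relations which shorten a random walk is due to Gromov \cite{Gr} and Silberman \cite{Si}. Our version uses walks on an expander, as in derandomisation \cite{RV}, with the graphs of \cite{AGHP}, and an averaging argument like the one for metric Markov cotype in \cite{MN}.

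Section \ref{sec:prelim} collects the facts we need about orders, pieces and the circle. In Section \ref{sec:circle} we construct an action of an addressed group on the circle and analyse a point stabiliser. In Section \ref{sec:T} we find words which force property (T). Theorems \ref{thm:main}, \ref{thm:embed} and \ref{thm:order} are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Groups act on the left, and homeomorphisms of the line and circle preserve orientation. We use three standard facts, which may be found in \cite{CR}. A countable group is left-orderable if and only if it embeds in $\Homeo(\RR)$. A free product of left-orderable groups is left-orderable. A group is left-orderable if and only if, for all non-trivial elements $g_1,\ldots,g_k$, there are signs $\e_i$ such that the semigroup generated by $g_1^{\e_1},\ldots,g_k^{\e_k}$ does not contain $1$.

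\begin{lemma}\label{lem:lo}
\begin{enumerate}[(i)]
\item\label{it:stab} If $G$ acts on $\RR$, and the stabiliser of some point $z$ is left-orderable, then $G$ is left-orderable.
\item\label{it:limit} A direct limit of left-orderable groups is left-orderable, whether or not the maps of the system are injective.
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{it:stab}, declare $g$ to be positive if $gz>z$, or if $gz=z$ and $g$ is positive in the stabiliser. For \ref{it:limit}, suppose that $g_1,\ldots,g_k$ violate the criterion above in the limit. This is witnessed by $2^k$ equations. They hold, for suitable preimages of the $g_i$, in some group of the system. The preimages are non-trivial, so that group is not left-orderable.
\end{proof}

Let $\mathcal{R}$ be a set of cyclically reduced words and let $\widetilde{\mathcal R}$ consist of all cyclic permutations of its elements and their inverses. A \emph{piece} is a common initial subword of two distinct elements of $\widetilde{\mathcal R}$. The condition $C(p)$ holds if no element of $\widetilde{\mathcal R}$ is a product of fewer than $p$ pieces. A group with a finite $C(7)$ presentation is hyperbolic \cite{GS}. Call a word \emph{uniquely positioned} if it is an initial subword of exactly one element of $\widetilde{\mathcal R}$. The next lemma is the counting argument of \cite[Section 3.3]{DJ}, in the case of a free group.

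\begin{lemma}\label{lem:count}
If every element of $\mathcal R$, or its inverse, contains $p$ disjoint uniquely positioned subwords then $C(p)$ holds.
\end{lemma}
\begin{proof}
Subwords and inverses of pieces are pieces, so no piece contains a uniquely positioned word or its inverse. Suppose that an element of $\widetilde{\mathcal R}$ is a product of $k$ pieces, and write it round a circle. Each of the $p$ subwords has one of the $k$ points of subdivision in its interior, so $k\ge p$.
\end{proof}

Let $\TT$ be the real projective line. An \emph{arc} is a closed interval of $\TT$, neither a point nor the whole of $\TT$. A homeomorphism is \emph{supported in} an arc if it is the identity outside the interior of that arc. Given any family of homeomorphisms supported in pairwise disjoint arcs, their \emph{product} is the map which agrees with each on its own arc and is the identity elsewhere. It is a bijection preserving the cyclic order, so is a homeomorphism, even when the family is infinite.

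A homeomorphism of $\TT$ lifts to a homeomorphism of the universal cover $\RR$, uniquely up to deck transformations. If a lift of $f$ has a fixed point, then it fixes every point which lies above a fixed point of $f$.

\section{Addressed groups as groups of homeomorphisms}\label{sec:circle}

Throughout this section $G$ is an addressed group over a countable left-orderable group $H$. When a pair $r\in\Omega^2$ is fixed we write $V$, $d_j$ and $f_j$ for $V_r$, $d_{r,j}$ and $f_{r,j}$.

\subsection{The arcs of a relation}\label{sec:arcs}

Choose pairwise disjoint arcs $B$ and $D(y)$, for $y\in X\cup X^{-1}$. Arrange that some arc $J$ contains $B$ and all $D(y)$ with $y\in X$, and is disjoint from all $D(y)$ with $y\in X^{-1}$. Let $H$ act faithfully on $\TT$ by homeomorphisms supported in $B$. Let each $y\in X$ act as a projective transformation which maps the closure of $\TT\setminus D(y^{-1})$ onto $D(y)$. The same statement then holds for $y\in X^{-1}$.

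For a non-empty reduced word $g=y_1\cdots y_k$ in $F$ set $D(g)=y_1\cdots y_{k-1}D(y_k)$. The usual ping-pong argument gives the following.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} If $g$ is an initial subword of $g'$ then $D(g')\subseteq D(g)$. If neither is an initial subword of the other then $D(g)\cap D(g')=\emptyset$.
\item\label{D2} If $g$ ends in $y$ then $g$ maps the closure of $\TT\setminus D(y^{-1})$ onto $D(g)$.
\item\label{D3} Let $g$ be a word in $X\cup H$, let $\bar g$ be obtained from $g$ by deleting the letters of $H$, and let $y\in X$. Then $g$ and $\bar g$ agree on $D(y)$, and map it onto $D(\bar gy)$.
\end{enumerate}
For \ref{D3}, note that the successive images of $D(y)$ stay in $\bigcup_{y'\in X}D(y')$, where $H$ acts trivially. By \ref{D2}, a non-trivial element of $F$ moves $B$ off itself, so $F$ acts faithfully.

The addresses of all pairs $r$ are distinct reduced words of length $4$ beginning with $a$. Hence, as $c$ runs over the addresses, the arcs $D(c)$ are pairwise disjoint and lie in $D(a)$. Set
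\[K_1=D(a),\qquad K_2=D(a^{-1}),\qquad K_3=D(b^{-1}),\qquad K_4=D(b).\]
By \ref{D2}, for every $r$,
\begin{equation}\label{eq:zoom}
d_j \textrm{ maps the closure of }\TT\setminus K_j\textrm{ onto }D(d_j).
\end{equation}
In particular $d_j^{-1}D(c)\subseteq K_j$ for every address $c\ne d_j$.

Now fix $r$ and write $V=g_0tg_1\cdots tg_n$. Set $u=g_0\cdots g_n$ and, for $1\le i\le n$, set $u_i=g_0\cdots g_{i-1}$ and $Q_i=u_iD(a)$. Then
\begin{equation}\label{eq:V}
V=(u_1tu_1^{-1})\cdots(u_ntu_n^{-1})\,u.
\end{equation}

\begin{lemma}\label{lem:disjoint}
The arcs $K_1,\ K_2,\ K_3,\ uK_4,\ Q_1,\ldots,Q_n$ are pairwise disjoint, and $uK_4\subseteq K_4$.
\end{lemma}
\begin{proof}
By \ref{D3}, $Q_i=D(\bar u_ia)$ and $uK_4=D(\bar ub)$. These words begin with $b$, so their arcs lie in $K_4$ and miss $K_1$, $K_2$ and $K_3$. As $g_i$ begins with $b$, the word $\bar u_ib$ is an initial subword of $\bar u$, and of $\bar u_k$ for $k>i$. Thus none of $\bar u_1a,\ldots,\bar u_na,\bar ub$ is an initial subword of another, and \ref{D1} applies.
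\end{proof}

Since $K_3$ misses both $K_4$ and $uK_4$, there is a homeomorphism $\theta_3$ of $\TT$ which is the identity on $K_3$ and agrees with $u$ on $K_4$. Set $\theta_4=\theta_3^{-1}u$. Then $u=\theta_3\theta_4$, and $\theta_j$ is the identity on $K_j$ for $j=3,4$. We make such a choice for every $r$.

\subsection{Solving the relations}\label{sec:solve}

The generator $t$ will act as a product of homeomorphisms $t_c$, one for each address $c$, with $t_c$ supported in $D(c)$. Those at $d_3$ and $d_4$ will be copies of $\theta_3$ and $\theta_4$. Those at $d_1$ and $d_2$ will be assembled from copies of the $t_c$ themselves, according to the following list.

\begin{defn}\label{def:rule}
Fix $r$, and let $c$ run over the addresses of all pairs. The \emph{rules at} $d_1$ are the triples
\begin{align*}
&(d_1\bar u_i,\ c,\ 1),\quad 1\le i\le n; & &(d_1d_2^{-1},\ c,\ -1),\quad c\ne d_2;\\
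&(d_1d_3^{-1},\ c,\ -1),\quad c\ne d_3; & &(d_1\bar ud_4^{-1},\ c,\ -1),\quad c\ne d_4.
\end{align*}
The \emph{rules at} $d_2$ are the triples $(d_2d_1^{-1},c,-1)$, with $c\ne d_1$. The addresses $d_3$ and $d_4$ are called \emph{terminal}, and have no rules. The \emph{arc} of a rule $(g,c,\e)$ is $gD(c)$.
\end{defn}

The arcs of the four kinds of rule at $d_1$ lie in $d_1Q_i$, $d_1K_2$, $d_1K_3$ and $d_1uK_4$, respectively, and those of the rules at $d_2$ lie in $d_2K_1$. From Lemma \ref{lem:disjoint} and \eqref{eq:zoom}, the arcs of the rules at an address $d$ are therefore pairwise disjoint, and lie in the interior of $D(d)$.

A \emph{chain from} an address $c_0$ is a sequence $(\gamma_1,c_1,\e_1),\ldots,(\gamma_k,c_k,\e_k)$, with $k\ge 0$, whose $i$th term is a rule at $c_{i-1}$. Its \emph{arc} is $\gamma_1\cdots \gamma_kD(c_k)$, and it is \emph{complete} if $c_k$ is terminal. Two distinct complete chains from $c_0$ differ in some term, as neither can extend the other. Hence their arcs are disjoint subsets of $D(c_0)$.

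For terminal addresses define $t_{d_j}=d_j\theta_jd_j^{-1}$, where $j=3,4$. By \eqref{eq:zoom} this is supported in $D(d_j)$. For any other address $d$ define $t_d$ to be the product, over all complete chains from $d$, of the homeomorphisms
\[(\gamma_1\cdots \gamma_k)\,t_{c_k}^{\e_1\cdots\e_k}\,(\gamma_1\cdots \gamma_k)^{-1}.\]
Grouping the chains according to their first terms gives
\begin{equation}\label{eq:fixed}
t_d=\prod_{(g,c,\e)\textrm{ a rule at }d} g\,t_c^{\e}\,g^{-1}.
\end{equation}
Let $t$ act as the product of all the $t_c$. It is supported in $D(a)$, it preserves each $D(c)$ and the arc of each complete chain, and it fixes every point which lies in the arc of no complete chain.

\begin{prop}\label{prop:action}
These homeomorphisms define an action of $G$ on $\TT$, which lifts to an action on $\RR$.
\end{prop}
\begin{proof}
Fix $r$ and set
\[\varphi_j=d_j^{-1}t_{d_j}d_j,\qquad \psi_j=\prod_{c\ne d_j}d_j^{-1}t_cd_j,\qquad \Lambda=\prod_{i=1}^n u_itu_i^{-1}.\]
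By \eqref{eq:zoom}, $\varphi_j$ is the identity on $K_j$ and $\psi_j$ is supported in $K_j$, and $f_j=\varphi_j\psi_j=\psi_j\varphi_j$. The homeomorphism $\psi_4'=u\psi_4u^{-1}$ is supported in $uK_4$, and the $i$th factor of $\Lambda$ is supported in $Q_i$. By \ref{D3} we may replace $u$ by $\bar u$ in $\psi_4'$, and $u_i$ by $\bar u_i$ in $\Lambda$. Thus \eqref{eq:fixed} and the definition of $t_{d_3}$ and $t_{d_4}$ say precisely that
\[\varphi_1=\Lambda\,(\psi_2\psi_3\psi_4')^{-1},\qquad \varphi_2=\psi_1^{-1},\qquad \varphi_3=\theta_3,\qquad \varphi_4=\theta_4.\]
Consequently
\begin{equation}\label{eq:f34}
f_3f_4=\psi_3\theta_3\theta_4\psi_4=\psi_3\psi_4'\,u\qquad\textrm{and}\qquad f_2=\psi_1^{-1}\psi_2.
\end{equation}
Using \eqref{eq:V},
\[f_1f_2f_3f_4=\varphi_1\psi_2\psi_3\psi_4'\,u=\Lambda u=V,\]
so $G$ acts on $\TT$.

Each element of $X\cup H\cup\{t\}$ maps $J$ into itself. Give it the unique lift which maps every component of the preimage $\tilde J$ of $J$ into itself. This defines an action of $H*F*\la t\ra$ on $\RR$, in which $V$ maps every component of $\tilde J$ into itself. The lift of $t$ has a fixed point, and hence so does the lift of each $f_j$.

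Let $z$ be an endpoint of $K_4$ and let $\tilde z$ lie above $z$. As $f_4$ fixes $z$, its lift fixes $\tilde z$. Next, $f_3$ fixes the endpoints of $K_3$, so its lift preserves each component of the preimage of $\TT\setminus K_3$. Each of these contains exactly one component of $\tilde J$, and $f_3z=uz\in J$. Hence $f_3\tilde z$ lies in the same component of $\tilde J$ as $\tilde z$. Finally $uz$ is an endpoint of $uK_4$, so is fixed by $f_2$ and $f_1$, and their lifts fix $f_3\tilde z$. The two sides of \eqref{eq:rel} thus lift the same homeomorphism of $\TT$ and send $\tilde z$ into the same component of $\tilde J$. Therefore they are equal.
\end{proof}

\subsection{Reduction to the free product}\label{sec:redn}

We do not claim that the action just constructed is faithful. Instead we show that a typical point has left-orderable stabiliser.

There are only countably many points which are endpoints of an arc $D(g)$, or are fixed by a non-trivial element of $F$. As $G$ is countable, some orbit $Z=Gz_0$ in $\TT$ contains none of them. Present $H$ by its multiplication table, and let $\cY$ be the cover of the presentation complex of $G$ corresponding to the stabiliser $G_{z_0}$. Its vertex set is $Z$. For each generator $s$ and vertex $z$ it has an edge from $z$ to $sz$, and words are read along paths from right to left. The initial vertex of a $t$-edge is called its \emph{position}.

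For each $r$ and $z\in Z$ there is a $2$-cell $\Delta(r,z)$, bounded by the paths from $z$ which read $V$ and $f_1f_2f_3f_4$. We call these \emph{regions}. Deleting all regions leaves a complex $\cY_0$, which is a connected cover of the presentation complex of $H*F*\la t\ra$.

Consider a region $\Delta=\Delta(r,z)$, and set $w=uz$, $w'=f_3f_4z$ and $w''=f_2w'$. From \eqref{eq:f34},
\begin{equation}\label{eq:w}
w'=\psi_3\psi_4'w\qquad\textrm{and}\qquad w''=\psi_1^{-1}\psi_2w'.
\end{equation}
So each arc of Lemma \ref{lem:disjoint} contains all or none of $w$, $w'$ and $w''$. The occurrences of $t$ in $f_4$, $f_3$, $f_2$ and $f_1$ have positions $d_4z$, $d_3f_4z$, $d_2w'$ and $d_1w''$, respectively.

\begin{defn}\label{def:marked}
The \emph{marked occurrence} of $t$ in the boundary of $\Delta$ is the one in $f_1$ if $w\notin K_1$, and the one in $f_2$ if $w\in K_1$. The edge which carries it is the \emph{marked edge} of $\Delta$.
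\end{defn}

The marked edge has position $d_1w''\in D(d_1)$ in the first case, and $d_2w\in d_2K_1\subseteq D(d_2)$ in the second. This position determines the address $d_j$, and so $r$ and $j$. It then determines the point to which $f_j$ is applied, and so $z$. Hence distinct regions have distinct marked edges.

\begin{lemma}\label{lem:depend}
Let the marked edge of $\Delta$ have position $\zeta\in D(d)$, where $d$ is an address. Suppose that an unmarked occurrence of $t$ in the boundary of $\Delta$ lies on the marked edge of some region, and has position $\zeta'\in D(c)$, where $c$ is an address. Then there is a rule $(g,c,\e)$ at $d$ such that $\zeta=g\zeta'$ or $\zeta=gt\zeta'$.
\end{lemma}
\begin{proof}
Recall that $\zeta'$ lies in $D(d_{r',1})$ or in $d_{r',2}K_1$, for some $r'$. We consider the possible occurrences in turn, using \eqref{eq:zoom} and \eqref{eq:w}.
\begin{enumerate}[1.]
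\item \emph{The $i$th occurrence in $V$.} By \eqref{eq:V}, its position is $u_i^{-1}w_i$, where $w_i$ is the image of $w$ under the factors of $\Lambda$ with index greater than $i$. As $\zeta'\in D(a)$ we have $w_i\in Q_i$. Hence $w_i=w=w''$ and $\zeta=d_1\bar u_i\zeta'$.
\item \emph{The occurrence in $f_4$.} Here $\zeta'=d_4z$ is not in $D(d_4)$, so $z\in K_4$. Then $w''=u\psi_4z=\bar uf_4z$, and $\zeta=d_1\bar ud_4^{-1}t\zeta'$.
\item \emph{The occurrence in $f_3$.} Here $\zeta'=d_3f_4z$ is not in $D(d_3)$, so $f_4z\in K_3$. Then $f_4z=\theta_3f_4z=\psi_4'w$, whence $w=f_4z\in K_3$. Thus $w''=f_3w$ and $\zeta=d_1d_3^{-1}t\zeta'$.
\item \emph{The occurrence in $f_2$, where $w\notin K_1$.} If $w'\notin K_2$ then $\zeta'=d_2w'$ lies in $D(d_2)\setminus d_2K_1$, which is impossible. So $w'\in K_2$, and $\zeta=d_1f_2w'=d_1d_2^{-1}t\zeta'$.
\item \emph{The occurrence in $f_1$, where $w\in K_1$.} Here $w''=\psi_1^{-1}w=f_1^{-1}w$ and $\zeta'=d_1w''$. Hence $\zeta=d_2w=d_2f_1w''=d_2d_1^{-1}t\zeta'$.
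\end{enumerate}
In each of the last four cases $f_j$ is applied to a point of $K_j$. This point is not an endpoint of $K_j$, by the choice of $Z$, so $c\ne d_j$. The required rule is therefore among those of Definition \ref{def:rule}.
\end{proof}

\begin{lemma}\label{lem:free}
Every finite non-empty set $S$ of regions contains a region whose marked edge is traversed exactly once, in total, by the boundaries of the regions in $S$.
\end{lemma}
\begin{proof}
Suppose not. As marked edges are distinct, the marked edge of each region in $S$ carries an unmarked occurrence from some region in $S$. Since $S$ is finite, Lemma \ref{lem:depend} then gives $k\ge1$, non-terminal addresses $c_i$ and points $\zeta_i\in Z\cap D(c_i)$, indexed modulo $k$, such that
\[\zeta_{i-1}=\gamma_it^{\eta_i}\zeta_i,\]
where $\eta_i\in\{0,1\}$ and $(\gamma_i,c_i,\e_i)$ is a rule at $c_{i-1}$.

Suppose that some $\zeta_{i-1}$ lies in the arc of a complete chain, and choose $i$ so that this chain is as short as possible. The chain starts from $c_{i-1}$, which is not terminal, so it is non-empty. As $\zeta_{i-1}\in \gamma_iD(c_i)$, its first term is $(\gamma_i,c_i,\e_i)$. Deleting this term leaves a shorter complete chain, whose arc contains $t^{\eta_i}\zeta_i$. That arc is $t$-invariant, so it contains $\zeta_i$, a contradiction.

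Hence $t$ fixes every $\zeta_i$, and so $\gamma=\gamma_1\cdots \gamma_k\in F$ fixes $\zeta_0$. But $\gamma$ maps $D(c_0)$ into its interior, so $\gamma\ne1$. This contradicts the choice of $Z$.
\end{proof}

\begin{prop}\label{prop:stab}
The stabiliser $G_{z_0}$ is left-orderable.
\end{prop}
\begin{proof}
Let $S$ be a finite set of regions. No $t$-edge lies in a $2$-cell of $\cY_0$. By Lemma \ref{lem:free}, the regions of $S$ may therefore be collapsed one after another, each through its marked edge. Thus $\cY_0\cup S$ deformation retracts onto the complex $\cY_S$ obtained from $\cY_0$ by deleting these edges. In particular $\cY_S$ is connected.

Now $\cY_0$ is obtained from $\cY_S$ by attaching edges only. Hence $\pi_1(\cY_S)$ embeds in $\pi_1(\cY_0)$, which embeds in the left-orderable group $H*F*\la t\ra$. So $\pi_1(\cY_0\cup S)$ is left-orderable. As $G_{z_0}\cong\pi_1(\cY)$ is the direct limit of these groups, Lemma \ref{lem:lo}\ref{it:limit} completes the proof.
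\end{proof}

\section{Words which force property (T)}\label{sec:T}

An addressed group has only $|\Omega|^2$ relations of the form \eqref{eq:rel}, far too few to shorten every word of a given large length. In this section we show that $|\Omega|^2$ well chosen words suffice.

\begin{prop}\label{prop:T}
Let $\ell\ge1$ and let $m\ge2$ be a power of $2$. There are a finite set $\Omega$ and positive words $W_{\w,\s}$, for $(\w,\s)\in\Omega^2$, in symbols $s_{i,\tau}$, where $1\le i\le m$ and $\tau\in\Omega$, with the following property. Suppose that a group $G$ is generated by elements $s_{i,\tau}$, such that
\begin{enumerate}[1.]
\item $s_{m,\tau}=1$ for all $\tau$, and
\item each $W_{\w,\s}$ is equal in $G$ to a product of at most $\ell$ elements of the set $\{s_{i,\w}^{\pm1},\,s_{i,\s}^{\pm1}:1\le i\le m\}$.
\end{enumerate}
Then $G$ has property (T).
\end{prop}
\begin{proof}
\emph{The words.} Let $L=32\ell^2m^2$, let $q\ge 6L^2$ be a power of $2$, and let $\Omega=\FF_q^{3L}$. Choose a map $\iota:\FF_q\to\{1,\ldots,m\}$ with fibres of equal size. Given $\w\in\Omega$ and $\s=(\alpha_1,\beta_1,\gamma_1,\ldots,\alpha_L,\beta_L,\gamma_L)\in\Omega$, define
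\[\w_1=\w,\qquad \w_{j+1}=\w_j+\alpha_j(1,\beta_j,\ldots,\beta_j^{3L-1}),\qquad y_j=(\iota(\gamma_j),\w_j),\]
and set $W_{\w,\s}=s_{y_1}\cdots s_{y_L}$. We regard $(\w,\s)$ as uniformly distributed on $\Omega^2$. Each $y_j$ is then uniformly distributed on $Y=\{1,\ldots,m\}\times\Omega$. For a random vector $\xi$ in a real Hilbert space, or a vector valued function $\xi$ on $Y$, write $\|\xi\|_2^2=\EE\|\xi\|^2$.

The transition operator of the Markov chain $(\w_j)$ is diagonalised by the characters $\w\mapsto(-1)^{\operatorname{Tr}(\kappa\cdot\w)}$, where $\kappa=(\kappa_0,\ldots,\kappa_{3L-1})\in\Omega$. Averaging first over $\alpha_j$ shows that the eigenvalue is the proportion of $\beta\in\FF_q$ with $\sum_i\kappa_i\beta^i=0$. If $\kappa\neq0$ this is at most $3L/q\le 1/(2L)$. The first coordinate of $y_j$ is independent of $\w_j$ and of $y_1,\ldots,y_{j-1}$. Hence, for every vector valued function $\xi$ on $Y$ with mean zero, and for $1\le j\le L$,
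\begin{equation}\label{eq:mix}
\big\|\,\EE[\xi(y_j)\mid y_1,\ldots,y_{j-1}]\,\big\|_2\le\frac1{2L}\|\xi\|_2.
\end{equation}

\emph{An upper bound.} Let $G$ act by affine isometries on a real Hilbert space, with linear part $\pi$. For a point $v$ set
\[E(v)=\frac1{|\Omega|}\sum_{y\in Y}\|s_yv-v\|^2\qquad\textrm{and}\qquad Av=\frac1{|Y|}\sum_{y\in Y}s_yv.\]
Write $W=W_{\w,\s}$. By hypothesis 2 and the triangle inequality,
\[\|Wv-v\|^2\le\ell^2\sum_{i=1}^m\big(\|s_{i,\w}v-v\|^2+\|s_{i,\s}v-v\|^2\big).\]
Averaging over $(\w,\s)$ gives
\begin{equation}\label{eq:upper}
\|Wv-v\|_2^2\le2\ell^2E(v).
\end{equation}

\emph{A lower bound.} Let $v_k=A^kv$. For $1\le j\le L$ define $\xi_j(y)=s_yv_{L-j}-v_{L-j+1}$, a function on $Y$ with mean zero. Set
\[Z_0=v_L-v\qquad\textrm{and}\qquad Z_j=\pi(s_{y_1}\cdots s_{y_{j-1}})\,\xi_j(y_j).\]
Then $Z_j=s_{y_1}\cdots s_{y_j}v_{L-j}-s_{y_1}\cdots s_{y_{j-1}}v_{L-j+1}$ for $j\ge1$, so $Wv-v=\sum_{j=0}^LZ_j$. Also $\|Z_j\|_2=\|\xi_j\|_2$ for $j\geq 1$. If $0\le i<j$ then $Z_i$ and $\pi(s_{y_1}\cdots s_{y_{j-1}})$ depend only on $y_1,\ldots,y_{j-1}$. From \eqref{eq:mix} and the Cauchy--Schwarz inequality,
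\[|\EE\la Z_i,Z_j\ra|\le\frac1{2L}\|Z_i\|_2\|Z_j\|_2.\]
As $\sum_{i\ne j}\|Z_i\|_2\|Z_j\|_2\le L\sum_j\|Z_j\|_2^2$, it follows that
\begin{equation}\label{eq:lower}
\|Wv-v\|_2^2\ge\frac12\sum_{j=1}^L\|\xi_j\|_2^2.
\end{equation}

\emph{The fixed point.} By \eqref{eq:upper} and \eqref{eq:lower} there is $j$ such that $\|\xi_j\|_2^2\le4\ell^2E(v)/L$. Let $v'=v_{L-j}$. By hypothesis 1, $\xi_j$ takes the value $v'-Av'$ on a proportion at least $1/m$ of $Y$, so $\|Av'-v'\|^2\le m\|\xi_j\|_2^2$. Therefore
\[E(v')=m\big(\|\xi_j\|_2^2+\|Av'-v'\|^2\big)\le2m^2\|\xi_j\|_2^2\le\frac14E(v).\]
Since $A$ does not increase distances, $\|v'-v\|\le L\|Av-v\|\le L\sqrt{E(v)}$. Iterating the passage from $v$ to $v'$ thus gives a Cauchy sequence. The function $E$ vanishes at its limit, which is therefore fixed by $G$.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:order}]
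In the action on $\TT$ given by Proposition \ref{prop:action}, both $H$ and $F$ act faithfully, so they embed in $G$. Every finite orbit of $a$ lies in $D(a)\cup D(a^{-1})$, and every finite orbit of $b$ lies in $D(b)\cup D(b^{-1})$. Hence $G$ has no finite orbit.

In the lifted action on $\RR$, the stabiliser of a point above $z_0$ is a subgroup of $G_{z_0}$, so is left-orderable by Proposition \ref{prop:stab}. By Lemma \ref{lem:lo}\ref{it:stab}, $G$ is left-orderable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Let $h_1,\ldots,h_k$ generate $H$, where $k\geq 0$, and fix $p\ge7$. Let $m>k+4$ be a power of $2$ and let
\[\ell=3\big(36+p(p+9)/2\big).\]
Take $\Omega$ and the words $W_{\w,\s}$ from Proposition \ref{prop:T}, and substitute
\[s_{1,\tau}=b,\quad s_{2,\tau}=bab,\quad s_{3,\tau}=btb,\quad s_{4,\tau}=bx_\tau b,\quad s_{4+i,\tau}=bh_ib\quad(1\le i\le k),\]
with the empty word for the remaining symbols. Each $W_{\w,\s}$ becomes either admissible or empty. For $r=(\w,\s)$ define
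\[U_r=\prod_{j=1}^p\big(ba^jx_\w x_\s b\big)\qquad\textrm{and}\qquad V_r=W_{\w,\s}U_r.\]
The words $V_r$ are admissible; let $G$ be the corresponding addressed group over $H$. By Theorem \ref{thm:order}, $G$ is left-orderable and contains $H$.

The elements $s_{i,\tau}$ generate $G$, and $s_{m,\tau}=1$. In $G$ we have
\[W_{\w,\s}=f_{r,1}f_{r,2}f_{r,3}f_{r,4}\,U_r^{-1}.\]
The right hand side is a word of length $36+p(p+9)/2$ in $a$, $b$, $t$, $x_\w$, $x_\s$ and their inverses. Each of these letters is a product of at most three of the elements $s_{i,\w}^{\pm1}$ and $s_{i,\s}^{\pm1}$. Proposition \ref{prop:T} therefore applies, and $G$ has property (T).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be the group of the preceding proof, with $H=1$, $k=0$ and the given value of $p$. It is left-orderable and has property (T). By Theorem \ref{thm:order} it contains $F$, so is infinite, and it acts on the circle with no finite orbit. It remains to verify $C(p)$ for the finitely many relators
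\[R_r=V_r^{-1}f_{r,1}f_{r,2}f_{r,3}f_{r,4}.\]

The word $V_r^{-1}$ is reduced, and begins and ends with $b^{-1}$. The words $f_{r,j}$ are reduced. They begin with $a,\ a^{-1},\ b^{-1},\ b$ and end with $a^{-1},\ a,\ b,\ b^{-1}$, for $j=1,2,3,4$ respectively. Hence $R_r$ is cyclically reduced.

In $W_{\w,\s}$ every letter $x_\tau$ has $b$ on both sides. So, among all the cyclic words $R_{r'}^{\pm1}$, the subword $x_\w x_\s$ occurs only when $r'=r=(\w,\s)$, and then only in two ways. It occurs in the addresses $d_{r,j}$, where it is preceded by $t^{\pm1}a$. It also occurs $p$ times in the subword $U_r$ of $R_r^{-1}$, preceded by $ba^j$ once for each $j$. Therefore the words
\[ba^jx_\w x_\s,\qquad 1\le j\le p,\]
are disjoint, uniquely positioned subwords of $R_r^{-1}$. By Lemma \ref{lem:count} the presentation satisfies $C(p)$, and as $p\ge7$ the group $G$ is hyperbolic.
\end{proof}

\end{document}
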